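\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amscd,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\calb}{\mathcal B}
\newcommand{\calz}{\mathcal Z}
\newcommand{\Eu}{\underline{E}}
\newcommand{\Kr}{\widetilde K_0}
\newcommand{\pt}{\operatorname{pt}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\res}{\operatorname{res}}
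\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tel}{\operatorname{Tel}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{A realization theorem for classifying spaces\\ and groups without boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a proper equivariant complex $T$ which is an infinite cyclic covering of a finite one, we construct a group whose classifying space for proper actions consists of a finite complex and a single orbit of cones on $T$. We deduce that there are a finite aspherical $2$-complex, and closed aspherical manifolds of every dimension $n\ge4$, whose fundamental groups have no $\calz$-structure. This answers a question of Bestvina. These groups are not quasi-simply filtered either. We also obtain a group of type VF with no cocompact proper action on a contractible $CW$-complex, and counterexamples to Brown's fixed point formula for Euler characteristics of groups. Finally, we show that all finitely dominated aspherical complexes are homotopy finite if and only if $\Kr(\zz\pi)=0$ for all groups $\pi$ of type F.
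\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

We start from two facts of classical Lefschetz theory. A diffeomorphism $s$ of finite order of a compact manifold $M$ has Lefschetz number $\chi(M^s)$, and every self-map of a compact contractible ANR has a fixed point. L\"uck and Rosenberg \cite{LR} carry the Lefschetz theorem over to cocompact proper actions of discrete groups. Their last result says that the equivariant Euler characteristic can take any value, once the components of the fixed point sets have been prescribed.

Such invariants give information about the group itself when the space is contractible, and in that case one expects rigidity. Recall that a group is of \emph{type F} if it has a finite classifying space, and of \emph{type VF} if a subgroup of finite index is of type F. There are three basic questions.
\begin{itemize}
\item[(1)] Does every group of type VF act properly and cocompactly on a contractible $CW$-complex, so that the theory of \cite{LR} applies to it?
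\item[(2)] If there is such an action, is the orbifold Euler characteristic of the fixed point set of an element equal to the Euler characteristic of its centralizer?
\item[(3)] Can the universal covering of a finite aspherical complex be compactified by adding a $\calz$-set, so that the classical theory applies to it?
\end{itemize}
For hyperbolic groups all three answers are positive. We show that in general all three are negative. The reason is a realization theorem for the classifying space for proper actions $\Eu G$. Call a $\pi$-$CW$-complex \emph{periodic} if it is $\pi$-homotopy equivalent to a finite proper $(\pi\times\zz)$-$CW$-complex. Our main result is the following.

\begin{theorem}[Realization theorem]\label{the: realization}
Let $\pi$ be a discrete group and let $T$ be a non-empty periodic $\pi$-$CW$-complex. Then there are a group $G=N\rtimes\pi$ with $N$ torsion-free, a finite proper $G$-$CW$-complex $X$ and a $\pi$-map $j\colon T\to X$ with the following properties.
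\begin{enumerate}
\item The square
\[
\begin{CD}
G\times_\pi T @>j>> X\\
@VVV @VVV\\
G\times_\pi \Eu\pi @>>> \Eu G
\end{CD}
\]
is a $G$-homotopy pushout;
\item If $H\subseteq\pi$ is finite and $T^H=\emptyset$, then $X^H=\emptyset$ and the normalizer of $H$ in $G$ lies in $\pi$;
\item There is a map $\rho\colon X\to T$ such that $\rho\circ j\simeq\id_T$, while $\rho\circ g\circ j$ is nullhomotopic for every $g\in G-\pi$.
\end{enumerate}
If $T$ comes from a $(\pi\times\zz)$-complex of dimension $d$, one can take $\dim X\le d$.
\end{theorem}

The group $G$ is a variant of the groups of Bestvina and Brady \cite{BB}. The closest earlier construction is due to Leary \cite{Leary}, who applies their method to infinite periodic complexes. His homomorphism to $\zz$ vanishes on the translation of the complex, and this produces infinitely many orbits of cones. Ours sends the translation to $1$, and only one orbit remains. So the complex $T$ need not be contractible for $G$ to have good finiteness properties. We find the orbits by letting the group act on a coset complex, a technique used for right-angled Artin groups in \cite{MMV}. Sections \ref{sec: Euler} and \ref{sec: periodic} contain preliminaries, and the proof is given in Section \ref{sec: proof}.

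The main application concerns question (3). A \emph{weak $\calz$-structure} on a torsion-free group $G$ consists of a compact absolute retract $\overline E$, a $\calz$-set $Z\subseteq\overline E$, and a proper cocompact $G$-action on $\overline E-Z$. It is a \emph{$\calz$-structure} if in addition the translates of each compact set form a null family. Bestvina \cite{Bestvina} introduced these notions as a common generalization of the boundaries of hyperbolic and of CAT(0) groups, and asked whether every group of type F has a $\calz$-structure. Equivariant versions imply the Novikov conjecture \cite{FL}, and they relate the Euler class of L\"uck and Rosenberg to the $K$-theory of the action on the boundary \cite{EM}. As far as we know, even the weak form of the question, and the case of closed aspherical manifolds, have been open; see the survey \cite{Guilbault}.

\begin{theorem}[Groups without boundary]\label{the: boundary}
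There is a finite aspherical $2$-complex, and for every $n\ge4$ there is a closed smooth aspherical $n$-manifold, whose fundamental group has no weak $\calz$-structure and is not quasi-simply filtered.
\end{theorem}

The property of being quasi-simply filtered (QSF) is due to Brick and Mihalik \cite{BM} and is recalled in Section \ref{sec: boundary}. Its failure implies that the universal covering is not an ascending union of finite simply connected subcomplexes. It also implies that the group has no tame combing in the sense of Mihalik and Tschantz \cite{MT}. Po\'enaru \cite{Poenaru} has announced that all finitely presented groups are QSF; Theorem \ref{the: boundary} contradicts this. We construct the $2$-complex in Section \ref{sec: boundary} and the manifolds in Section \ref{sec: manifolds}.

In Section \ref{sec: finiteness} we treat question (1). Leary and Nucinkis \cite{LN} found groups of type VF with no finite model for $\Eu G$. The reason there is that some centralizer is not of type VF, or that there are infinitely many conjugacy classes of finite subgroups. This does not exclude other contractible complexes, and it does not decide whether a finitely dominated $\Eu G$ must be homotopy finite. For background on these conditions see \cite{Luck}.

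\begin{theorem}[Groups without cocompact model]\label{the: no model}
For every prime $p\ge23$ there is a group $G=N\rtimes\zz/p$ such that $N$ is of type F and $\Eu G$ is finitely dominated, but no finite proper $G$-$CW$-complex is contractible, or even acyclic.
\end{theorem}

For torsion-free groups it is an old problem whether a finitely dominated classifying space is homotopy finite. We do not settle it. We do show that it is equivalent to the conjecture in algebraic $K$-theory which is known to imply it.

\begin{theorem}\label{the: Wall}
Let $\pi$ be of type F and let $\xi\in\Kr(\zz\pi)$. Then $\pi$ is a retract of a group $G$ such that $BG$ is finitely dominated with finiteness obstruction $\ind_\pi^G\xi$. Hence the following are equivalent:
\begin{enumerate}
\item Every finitely dominated aspherical $CW$-complex is homotopy finite;
\item $\Kr(\zz\pi)=0$ for every group $\pi$ of type F.
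\end{enumerate}
\end{theorem}

In Section \ref{sec: Brown} we treat question (2). Let $G$ be of type FP over $\qq$. Write $\chi_s(G)$ for the value at $s\in G$ of the Hattori--Stallings rank of the trivial module, and put $\chi(G)=\chi_1(G)$. By Lemma \ref{lem: rank}, question (2) asks for the formula
\begin{equation}\label{eq: Brown}
\chi_s(G)=\chi(C_G(s))\qquad\text{for $s$ of finite order.}
\end{equation}
Brown \cite{Brown} conjectured it under suitable finiteness conditions and proved it in many cases, among them groups with a finite model for $\Eu G$. Chatterji and Mislin \cite{CM} made the conjecture precise. They put the $L^2$-Euler characteristic on the right, and assume that $G$ is FP over $\cc$ and that the centralizers of elements of finite order have finite $L^2$-Betti numbers. For $s$ of infinite order the prediction $\chi_s(G)=0$ is a case of the Bass conjecture, a proof of which was recently announced in \cite{OpenAI}. The part of the conjecture of \cite{CM} about elements of finite order is false.

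\begin{theorem}[Failure of the fixed point formula]\label{the: Brown}
For every $m\ge2$ there is a group $G=N\rtimes\langle s\rangle$, with $N$ of type F and $s$ of order $m$, such that:
\begin{enumerate}
\item There is a contractible finite proper $G$-$CW$-complex;
\item The centralizer of every finite subgroup is finitely presented and virtually of type FL over every field;
\item $\chi_s(G)\ne\chi(C_G(s))$.
\end{enumerate}
If $m$ is not a prime power, one can arrange $C_G(s)=\langle s\rangle$ and $\chi_s(G)=0$.
\end{theorem}

This is sharp: by Proposition \ref{pro: integral}, formula \eqref{eq: Brown} holds if the centralizers are virtually of type FP over $\zz$.

The sections are:\\[1mm]
\begin{tabular}{ll}
\ref{sec: Euler}. & Euler classes of groups\\
\ref{sec: periodic}. & Periodic complexes\\
\ref{sec: proof}. & The proof of the realization theorem\\
\ref{sec: finiteness}. & Finiteness obstructions of groups\\
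\ref{sec: Brown}. & The fixed point formula\\
\ref{sec: boundary}. & A group without boundary\\
\ref{sec: manifolds}. & Constructing closed aspherical manifolds\\
& References
\end{tabular}

\section{Euler classes of groups}\label{sec: Euler}

A $G$-$CW$-complex is \emph{proper} if its isotropy groups are finite, and \emph{finite} if it has finitely many orbits of cells. It is \emph{finitely dominated} if it is a $G$-homotopy retract of a finite one. A model for $\Eu G$ is a proper $G$-$CW$-complex in which every finite subgroup has a contractible fixed point set. We write $C_G(H)$ for the centralizer of $H$ in $G$.

Let $R$ be a commutative ring. An $RG$-chain complex is \emph{perfect} if it is quasi-isomorphic to a bounded complex of finitely generated projective modules. It then has a class in $K_0(RG)$. If two terms of a short exact sequence are perfect, so is the third, and the classes add. If the cellular $RG$-chain complex of a $G$-$CW$-complex $Y$ is perfect, we denote its class by $o^{RG}(Y)$. The group $G$ is of \emph{type FP over $R$} if its \emph{Euler class}
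\[
o^R(G):=o^{RG}(\pt)\in K_0(RG)
\]
is defined. It is of \emph{type FL over $R$} if moreover this class is a multiple of $[RG]$.

Suppose that $Y$ is finite and proper and that the orders of its isotropy groups are invertible in $R$. Then $o^{RG}(Y)$ is the alternating sum of the classes $[R[G/H]]$ over the equivariant cells $G/H\times D^k$. Thus it is the linearization of the equivariant Euler characteristic $\chi^G(Y)$ of \cite{LR}.

For $s\in G$ the \emph{Hattori--Stallings rank} $r_s\colon K_0(\qq G)\to\qq$ sends an idempotent matrix to the sum of the coefficients, in its trace, of the elements conjugate to $s$. By definition $\chi_s(G)=r_s(o^\qq(G))$.

\begin{lemma}\label{lem: rank}
\begin{enumerate}
\item For $H\subseteq G$ and $\xi\in K_0(\qq H)$ we have $r_s(\ind_H^G\xi)=\sum r_h(\xi)$, where $h$ runs through the $H$-conjugacy classes of elements of $H$ which are conjugate to $s$ in $G$;
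\item If $H\subseteq G$ has finite index and $s\in H$, then $r_s(\res_H\xi)=[C_G(s):C_H(s)]\cdot r_s(\xi)$ for $\xi\in K_0(\qq G)$;
\item If $Q$ is finite abelian and $V$ is a finitely generated $\qq Q$-module, then $r_s([V])=|Q|^{-1}\tr(s|V)$;
\item Let $Y$ be a finite proper $G$-$CW$-complex. For finite $H\subseteq G$ the $C_G(H)$-$CW$-complex $Y^H$ is finite. For $s$ of finite order,
\[
r_s\bigl(o^{\qq G}(Y)\bigr)=r_1\bigl(o^{\qq C_G(s)}(Y^s)\bigr).
\]
The right side is the orbifold Euler characteristic $\chi^{\qq C_G(s)}(Y^s)$ of \cite{LR}.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), (b) and (c) see \cite{Bass}. In (d) it suffices to treat $Y=G/F$ with $F$ finite. Conjugation by $g^{-1}$ assigns to $gF\in(G/F)^H$ a homomorphism $H\to F$ up to $F$-conjugacy, and this determines the $C_G(H)$-orbit of $gF$. So there are finitely many orbits. For $H=\langle s\rangle$ they correspond to the $F$-conjugacy classes of elements $h\in F$ conjugate to $s$, and have isotropy groups isomorphic to $C_F(h)$. Both sides of the formula equal $\sum|C_F(h)|^{-1}$, the sum being over these classes.
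\end{proof}

\section{Periodic complexes}\label{sec: periodic}

All our periodic complexes are of the following kind.

\begin{example}\label{exa: telescope}
Let $f$ be a cellular $\pi$-self-map of a finite proper $\pi$-$CW$-complex $K$. Its \emph{mapping telescope} is
\[
\Tel(f)=K\times[0,1]\times\zz\,\big/\,(z,1,n)\sim(f(z),0,n+1).
\]
With $\zz$ acting by translation, it is a finite proper $(\pi\times\zz)$-$CW$-complex of dimension $\dim K+1$. We have $\Tel(f)^H=\Tel(f^H)$ for $H\subseteq\pi$. The homology and homotopy groups of this space are the colimits of those of $K^H$ under iteration of $f^H$. In particular its homology with coefficients in any field is finite-dimensional.
\end{example}

The next lemma is Mather's trick \cite{Mather}.

\begin{lemma}\label{lem: Mather}
A finitely dominated proper $\pi$-$CW$-complex $T$ is periodic, and $T\times S^1$ is $\pi$-homotopy finite. A homotopy pushout of finitely dominated proper $\pi$-$CW$-complexes is finitely dominated.
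\end{lemma}

\begin{proof}
Choose cellular $\pi$-maps $i\colon T\to K$ and $r\colon K\to T$ with $K$ finite and $r\circ i\simeq_\pi\id$. The complex $K$ is proper, since it maps to $T$. The mapping tori of $i\circ r$, of $r\circ i$ and of $\id_T$ are $\pi$-homotopy equivalent, and so are the telescopes. This gives the first sentence. It follows that the product of the homotopy pushout with $S^1$ is homotopy finite, and this product retracts onto the homotopy pushout.
\end{proof}

A simplicial complex is \emph{flag} if every finite set of pairwise adjacent vertices spans a simplex.

\begin{lemma}\label{lem: flag}
Every finite proper $P$-$CW$-complex of dimension $d$ is $P$-homotopy equivalent to a flag complex $L$ of dimension at most $d$ with a simplicial $P$-action such that there are finitely many orbits of simplices, and the stabilizer $P_\sigma$ of each simplex $\sigma$ is finite and fixes $\sigma$ pointwise.
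\end{lemma}

\begin{proof}
We follow \cite[Theorem 2C.5]{Hatcher}, one orbit of cells at a time. Suppose a cell $P/H\times D^k$ is to be attached to a simplicial complex $L'$ on which stabilizers fix simplices pointwise. Approximate the attaching map $S^{k-1}\to (L')^H$ by a simplicial map, and attach one translate of its simplicial mapping cone for each coset in $P/H$. When all cells have been treated, pass to the barycentric subdivision, which is flag.
\end{proof}

\section{The proof of the realization theorem}\label{sec: proof}

Put $P=\pi\times\zz$ and let $t$ generate the second factor. By Lemma \ref{lem: flag} we may assume that $T$ is a flag complex $L$ with a $P$-action as described there.

Let $A$ be the \emph{right-angled Artin group} of $L$. Its generators are the vertices of $L$, and its relations say that adjacent vertices commute. The group $P$ acts on $A$ by permuting the generators. Define
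\[
\Gamma=A\rtimes P,\qquad \phi\colon\Gamma\to\zz,\qquad G=\ker\phi,
\]
where $\phi(v)=1$ for each vertex $v$, $\phi(t)=1$ and $\phi(\pi)=0$. The projection $\Gamma\to\pi$ restricts to a retraction $G\to\pi$. Its kernel $N$ lies in $A\rtimes\zz$ and is therefore torsion-free.

For $\sigma$ a simplex of $L$ or the empty set, let $A_\sigma\cong\zz^{|\sigma|}$ be the subgroup generated by the $|\sigma|$ vertices of $\sigma$. Let $\calb$ be the set of all cosets $aA_\sigma\subseteq A$, ordered by inclusion, and let $B$ be its order complex. The group $\Gamma$ acts on the set $A$ by $(b,p)\cdot a=b\,p(a)$. Hence it acts on $\calb$, and $B$ is a $\Gamma$-$CW$-complex. Let $B'\subseteq B$ be the subcomplex spanned by the cosets with $\sigma\neq\emptyset$.

\begin{lemma}\label{lem: building}
The space $B^F$ is contractible for every finite subgroup $F\subseteq\Gamma$.
\end{lemma}

\begin{proof}
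For a finite flag complex $L_0$, the corresponding complex $B(L_0)$ is the Davis realization of a right-angled building. It has a complete CAT(0) metric in which the intervals of the poset are unit cubes \cite{CD}, \cite{DavisBuildings}. So a finite group of automorphisms of the poset has a non-empty convex fixed point set.

Now let $L_0$ run through the finite full subcomplexes of $L$ which are invariant under the image of $F$ in $P$, and which contain all generators needed to write the $A$-components of the elements of $F$. Each $B(L_0)$ is an $F$-invariant subcomplex of $B$, and $B^F$ is the directed union of the contractible complexes $B(L_0)^F$.
\end{proof}

\begin{lemma}\label{lem: orbits}
\begin{enumerate}
\item The $G$-$CW$-complex $B'$ is finite. The isotropy group of a $k$-simplex has the form $\zz^l\times F$ with $F$ finite and $k+l\le\dim L$;
\item $B$ is the $G$-pushout $B'\cup_{G\times_\pi L}\bigl(G\times_\pi\cone(L)\bigr)$.
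\end{enumerate}
\end{lemma}

\begin{proof}
If $\phi$ maps the $\Gamma$-isotropy group of a simplex onto $\zz$, then the $\Gamma$-orbit of the simplex is a single $G$-orbit. We use this twice.

(a) Every simplex of $B'$ is an $A$-translate of a chain $A_{\sigma_0}\subsetneq\dots\subsetneq A_{\sigma_k}$ with $\sigma_0\ne\emptyset$. So there are finitely many $\Gamma$-orbits. The isotropy group of this chain is $A_{\sigma_0}\times P_{\sigma_k}$. It contains a vertex of $L$, so $\phi$ maps it onto $\zz$. Its intersection with $G$ is $\zz^{|\sigma_0|-1}\times P_{\sigma_k}$, and $k+|\sigma_0|-1\le|\sigma_k|-1\le\dim L$.

(b) The vertices outside $B'$ are the singletons $\{a\}$. They are pairwise non-adjacent and form one $\Gamma$-orbit. The link of $\{1\}$ is the barycentric subdivision of $L$. The isotropy group of $\{1\}$ is $P$. Since $\phi(t)=1$, the singletons form one $G$-orbit, with isotropy group $P\cap G=\pi$.
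\end{proof}

\begin{lemma}\label{lem: retraction}
The order complex of $\calb-\{\{1\}\}$ retracts onto the link of the vertex $\{1\}$.
\end{lemma}

\begin{proof}
We use the normal form theorem for $A$; see \cite{Charney}. A word has minimal length, or is \emph{reduced}, if and only if it has no subword $v^{\pm1}wv^{\mp1}$ in which all letters of $w$ commute with $v$. Two reduced words for the same element differ by interchanges of neighboring commuting letters.

For a coset $c\ne\{1\}$ let $\tau(c)$ be the set of vertices $v$ such that some element of $c$ has a reduced word beginning with $v^{\pm1}$. This set is non-empty, it grows with $c$, and $\tau(A_\sigma)=\sigma$. Hence $c\mapsto A_{\tau(c)}$ is an order preserving retraction, provided that $\tau(c)$ is a simplex.

Write $c=aA_\sigma$ with $a$ of minimal length. No reduced word for $a$ ends in a letter from $\sigma$. So a reduced word for $a$, followed by one for $b\in A_\sigma$, is reduced. A letter can be moved to the front of this word only if it commutes with all letters before it. Therefore each $v\in\tau(c)$ is either a possible first letter of $a$, or a vertex of $\sigma$ which commutes with all letters of $a$. Any two such vertices commute. Since $L$ is flag, $\tau(c)$ is a simplex.
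\end{proof}

\begin{proof}[Proof of Theorem \ref{the: realization}]
(a) Multiply the pushout of Lemma \ref{lem: orbits} (b) by $\Eu G$, using the diagonal action. The result is a $G$-homotopy pushout, and we identify its four corners.

By Lemma \ref{lem: building}, $B\times\Eu G$ is a model for $\Eu G$. For a $\pi$-space $Y$ we have $(G\times_\pi Y)\times\Eu G\cong G\times_\pi(Y\times\Eu G)$, and $\Eu G$ restricts to a model for $\Eu\pi$. So $\cone(L)\times\Eu G$ is a model for $\Eu\pi$. The projection $L\times\Eu G\to L$ is a $\pi$-homotopy equivalence, because $L$ is proper.

Finally, $B'\times\Eu G$ is built by finitely many $G$-pushouts from pieces $G/H\times\Eu G\times(D^k,S^{k-1})$ with $H=\zz^l\times F$. A model for $\Eu H$ is $\rr^l$, so $G/H\times\Eu G$ is $G$-homotopy equivalent to the finite proper $G$-$CW$-complex $G\times_H\rr^l$. Make these replacements one after the other, and approximate the attaching maps by cellular ones. We obtain a finite proper $G$-$CW$-complex $X\simeq_G B'\times\Eu G$ with $\dim X\le\dim L$. Let $j\colon L\to X$ be the resulting $\pi$-map. Its composite with the $G$-map $X\to B'$ is homotopic to the inclusion of the link of $\{1\}$.

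(b) The assignment $aA_\sigma\mapsto\sigma$ defines a $\pi$-map from $B'$ to $L$. So $L^H=\emptyset$ implies $(B')^H=\emptyset$ and $X^H=\emptyset$. Then $B^H$ is a discrete set of vertices. It is contractible, so it consists of $\{1\}$ alone. The normalizer of $H$ fixes this vertex and hence lies in $\pi$.

(c) Let $\rho$ be the composite of $X\to B'$ with the retraction of Lemma \ref{lem: retraction}. Then $\rho\circ j\simeq\id$. For $g\notin\pi$ the vertex $g\cdot\{1\}$ is different from $\{1\}$. The retraction is thus defined on the whole cone $g\cdot\cone(L)$, and $\rho\circ g\circ j$ is nullhomotopic.
\end{proof}

\begin{example}
Let $\pi$ be trivial and let $L=\rr$ with vertex set $\zz$. Then $\Gamma=\langle v,t\mid[v,tvt^{-1}]\rangle$. The link $L$ is contractible, so $B'$ is a tree. Its quotient by $G$ is a circle with two vertices and two edges. One vertex has isotropy group $\zz$, and the other isotropy groups are trivial. Hence $G$ is free of rank two.
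\end{example}

\section{Finiteness obstructions of groups}\label{sec: finiteness}

Keep the notation of Theorem \ref{the: realization}. Let $R\subseteq\qq$ be a ring in which the orders of the finite subgroups of $\pi$ are invertible. The same then holds for $G$, since $N$ is torsion-free. If $o^R(\pi)$ and $o^{R\pi}(T)$ are defined, the pushout shows that $G$ is FP over $R$ and that
\begin{equation}\label{eq: Euler class}
o^R(G)=o^{RG}(X)+\ind_\pi^G\bigl(o^R(\pi)-o^{R\pi}(T)\bigr).
\end{equation}

We use the following results of Wall \cite{Wall}. A finitely dominated connected $CW$-complex $Y$ with fundamental group $\pi$ is homotopy finite if and only if its \emph{finiteness obstruction}, the image of $o^{\zz\pi}(\widetilde Y)$ in $\Kr(\zz\pi)$, is zero. If $\pi$ is finitely presented, every element of $\Kr(\zz\pi)$ is the finiteness obstruction of some such $Y$.

\begin{proof}[Proof of Theorem \ref{the: Wall}]
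Choose $Y$ with finiteness obstruction $-\xi$ and put $T=\widetilde Y$. By Lemma \ref{lem: Mather}, Theorem \ref{the: realization} applies, and $\Eu G$ is finitely dominated. The group $G$ is torsion-free, so $X$ is a finite free $G$-$CW$-complex and $\Eu G=EG$. By \eqref{eq: Euler class} the finiteness obstruction of $BG$ is $\ind_\pi^G\xi$.

As $\pi$ is a retract of $G$, the map $\ind_\pi^G$ is injective. Hence (a) implies (b). Conversely, if $BG$ is finitely dominated, then $G\times\zz$ is of type F by Lemma \ref{lem: Mather}, and $\Kr(\zz G)$ is a retract of $\Kr(\zz[G\times\zz])$. Hence (b) implies (a).
\end{proof}

The obstruction in the next proof is the one which Swan \cite{Swan} used for group actions on finite Moore spaces.

\begin{proof}[Proof of Theorem \ref{the: no model}]
Put $Q=\zz/p$, $R=\zz[1/p]$ and $\Lambda=R[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity. By Rim's theorem \cite{Rim}, the map $\Kr(\zz Q)\to\Kr(\zz[\zeta])$ is bijective. So is the map $\Kr(\zz[\zeta])\to\Kr(\Lambda)$, because the only prime above $p$ is the principal ideal $(1-\zeta)$. These groups are non-trivial for $p\geq23$ \cite[Theorem 11.1]{Washington}.

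Choose $Y$ with fundamental group $Q$ and non-zero finiteness obstruction, and apply Theorem \ref{the: realization} to $\pi=Q$ and $T=\widetilde Y$. By Lemma \ref{lem: Mather}, $\Eu G$ is finitely dominated. Dividing the pushout by $N$ shows that $BN$ is the mapping cone of a map $T\to N\backslash X$. The target is a finite complex. The source is simply connected and finitely dominated, hence homotopy finite. So $N$ is of type F.

Let $\kappa\colon K_0(RG)\to\Kr(\Lambda)$ be induced by $RG\to RQ\to\Lambda$. A non-trivial finite subgroup $F\subseteq G$ maps onto $Q$, so that $\Lambda\otimes_{RG}R[G/F]=\Lambda/(1-\zeta)=0$. Therefore $\kappa$ vanishes on the class of every finite proper $G$-$CW$-complex. This applies to $X$ and to $G/Q$, and \eqref{eq: Euler class} gives
\[
\kappa\bigl(o^R(G)\bigr)=-\kappa\bigl(\ind_Q^G o^{RQ}(T)\bigr)\ne0 .
\]
An acyclic finite proper $G$-$CW$-complex would have class $o^R(G)$. So there is none.
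\end{proof}

\section{The fixed point formula}\label{sec: Brown}

Let $Q=\langle s\rangle$ be cyclic of order $m$. The first lemma says that the defect in \eqref{eq: Brown} for $G$ is the defect in the Lefschetz formula for the non-compact space $T$.

\begin{lemma}\label{lem: defect}
Let $T$ be the telescope of a $Q$-self-map of a non-empty finite $Q$-$CW$-complex. Suppose that $T^H$ is empty or simply connected for each $H\subseteq Q$. Let $G$ be given by Theorem \ref{the: realization}. Then for each finite $H\subseteq G$ the group $N\cap C_G(H)$ is finitely presented and FL over every field. Moreover
\[
\chi_s(G)-\chi(C_G(s))=\frac{\chi(T^s)-L(s,T)}{m},
\]
where the Euler characteristic $\chi(T^s)$ and the Lefschetz number $L(s,T)$ are taken in rational homology.
\end{lemma}

\begin{proof}
Use the model for $\Eu G$ obtained from $X$ by attaching $G\times_Q\cone(T)$. Its $H$-fixed point set is contractible. It is obtained from $X^H$ by attaching a cone on $T^{g^{-1}Hg}$ for each $gQ\in(G/Q)^H$. The group $N\cap C_G(H)$ acts freely on it and on the set of these cones. By Lemma \ref{lem: rank} (d) there are finitely many orbits of cones and of cells of $X^H$.

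If one of the spaces $T^{g^{-1}Hg}$ is empty, its cone is an isolated point, so the whole fixed point set is a point and the group is trivial. Otherwise its classifying space is a finite complex with finitely many cones on simply connected spaces attached, so the group is finitely presented. By Example \ref{exa: telescope}, each orbit of cones contributes over a field a chain complex equivalent to a finite free one. So the group is FL over every field.

Since $G$ retracts onto the abelian group $Q$, the only element of $Q$ conjugate to $s$ is $s$. Hence $(G/Q)^s=C_G(s)/Q$. From \eqref{eq: Euler class}, its analogue for the $s$-fixed point sets, and Lemma \ref{lem: rank} we get
\begin{align*}
\chi_s(G)&=\chi^{\qq C_G(s)}(X^s)+\bigl(1-L(s,T)\bigr)/m,\\
\chi(C_G(s))&=\chi^{\qq C_G(s)}(X^s)+\bigl(1-\chi(T^s)\bigr)/m .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{the: Brown}]
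We use telescopes of the kind introduced by Conner and Floyd \cite{CF}. Suppose a finite group $F$ acts linearly on $S^k$, preserving the orientation, and has a free orbit. Then the degree of an $F$-self-map can be changed by any multiple of $|F|$ without changing the map outside the free part. Namely, choose a disk with disjoint translates, alter the map on it by an element of $\pi_k(S^k)$, and extend equivariantly.

First let $m$ be arbitrary. Let $Q$ act on the join $S^4=S^2*S^1$, trivially on $S^2$ and freely by rotations on $S^1$. The join of a map of degree $m$ on $S^2$ with $\id_{S^1}$ has degree $m$. Change it to a $Q$-map $f$ of degree $0$, make $f$ cellular, and put $T=\Tel(f)$. Then $T$ is contractible. For $H\ne1$ the space $T^H$ is the telescope of a map of degree $m$ on $S^2$, so it is simply connected and $\chi(T^H)=2$.

Since $T$ is contractible, the left arrow of the pushout is a non-equivariant homotopy equivalence. Hence so is the right arrow. Thus $X$ is contractible, and $N$ is of type F. Lemma \ref{lem: defect} gives (b), and it gives $\chi_s(G)-\chi(C_G(s))=1/m$.

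Now let $m=ab$ with $a,b\ge2$ coprime, and choose integers $k,l$ with $ka+lb=-1$. Let $Q$ act on $S^7=S^3*S^3$ through free linear actions of $\zz/a$ on the first and of $\zz/b$ on the second factor. There are equivariant self-maps of the factors of degrees $1+ka$ and $1+lb$. Their join has degree $klm$ and can be changed to a $Q$-map $f$ of degree $0$. Again $T=\Tel(f)$ is contractible, and its fixed point sets are empty or simply connected. So (a) and (b) hold as before. This time $T^s=\emptyset$. By Theorem \ref{the: realization} (b) we have $C_G(s)=Q$, whence $\chi(C_G(s))=1/m$. Lemma \ref{lem: defect} gives $\chi_s(G)=0$.
\end{proof}

A group which is virtually FL over $\qq$ has finite $L^2$-Betti numbers, and its $L^2$-Euler characteristic is $\chi$. So these groups are counterexamples to the conjecture of \cite{CM}. We now show that the fields in Theorem \ref{the: Brown} (b) cannot be replaced by $\zz$. The argument follows the methods of \cite{Brown} and \cite{Bass}, and is included only to show sharpness.

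\begin{proposition}\label{pro: integral}
Suppose that $G$ and the centralizers of all its elements of finite order are virtually of type FP over $\zz$. Then \eqref{eq: Brown} holds.
\end{proposition}

\begin{proof}
We use induction on the order $m$ of $s$; the case $m=1$ is trivial. By Lemma \ref{lem: rank} (b) we may pass to a subgroup of finite index containing $s$. So assume $G=N\rtimes\langle s\rangle$ with $N$ torsion-free. Then every finite subgroup embeds into the cyclic group $G/N$.

Let $p$ be a prime dividing $m$, and put $u=s^{m/p}$. The elements of order $p$ in $uN$ fall into finitely many conjugacy classes \cite[Lemma IX.13.2]{BrownBook}. Choose representatives $u=u_1,\dots,u_k$, with centralizers $C_1,\dots,C_k$. Let $Y$ be a finite-dimensional model for $\Eu G$; one exists because $G$ has finite virtual cohomological dimension \cite{BrownBook}. The points whose isotropy group has order divisible by $p$ form the subcomplex $S=\coprod_iG\times_{C_i}Y^{u_i}$. So $D=C_*(Y,S;\zz_{(p)})$ is a bounded complex of projective $\zz_{(p)}G$-modules. Its only homology module is the kernel of $\bigoplus_i\zz_{(p)}[G/C_i]\to\zz_{(p)}$, which is of type $\mathrm{FP}_\infty$. Hence $D$ is perfect, and
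\[
o^\qq(G)=[D\otimes\qq]+\sum_i\ind_{C_i}^G o^\qq(C_i).
\]

Let $e$ be an idempotent matrix over $\zz_{(p)}G$. Expand $\tr e=\tr e^{p^n}$ as a sum over cyclic words of length $p^n$. Rotating a word changes neither its coefficient nor the conjugacy class of its product. The element $s$ generates $G/N$ and so is not a $p$-th power. Hence a word whose product is conjugate to $s$ has $p^n$ distinct rotations. Thus $r_s(e)\in p^n\zz_{(p)}$ for all $n$, and $r_s([D\otimes\qq])=0$.

Suppose $h=gsg^{-1}$ lies in $C_i$. Then $\langle h,u_i\rangle$ is finite and embeds into $G/N$, so $u_i=h^{m/p}=gug^{-1}$. Therefore $i=1$ and $g\in C_1$. Lemma \ref{lem: rank} (a) now gives $\chi_s(G)=\chi_s(C_1)$.

Put $\overline C=C_1/\langle u\rangle$. For $h\in C_1$ the $p$ elements of $h\langle u\rangle$ have distinct images in $G/N$, so they are pairwise non-conjugate. It follows that $C_{\overline C}(\overline h)=C_{C_1}(h)/\langle u\rangle$. If $h$ has finite order, then $\langle h,u\rangle$ is cyclic, so $\overline C$ satisfies the hypothesis. Identify $\qq\overline C$ with the direct factor of $\qq C_1$ given by the idempotent $p^{-1}\sum_iu^i$. This shows $\chi_s(C_1)=\chi_{\overline s}(\overline C)/p$, and likewise $\chi(C_G(s))=\chi(C_{\overline C}(\overline s))/p$. The induction hypothesis, applied to $\overline s$, finishes the proof.
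\end{proof}

\section{A group without boundary}\label{sec: boundary}

A closed subset $Z$ of a compact absolute retract $\overline E$ is a \emph{$\calz$-set} if there is a homotopy $h_t\colon\overline E\to\overline E$ with $h_0=\id$ and $h_t(\overline E)\cap Z=\emptyset$ for $t>0$.

A simply connected simplicial complex $E$ is \emph{QSF} if for each finite connected subcomplex $C$ there are a finite simply connected complex $D$ and a cellular map $q\colon D\to E$ which restricts to a homeomorphism $q^{-1}(C)\to C$. For the universal covering of a finite complex this property depends only on the fundamental group \cite{BM}. That group is then called QSF.

We will apply Theorem \ref{the: realization} with trivial $\pi$ to a complex which imitates the Whitehead manifold. Let $f$ be a cellular self-map of $S^1\vee S^1$ which acts on the free group $\langle x,y\rangle$ by
\[
x\mapsto x,\qquad y\mapsto yxy^{-1}.
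\]
This endomorphism is injective, because the two images do not commute. Put $T=\Tel(f)$. Its fundamental group is
\begin{equation}\label{eq: Pi}
\Pi=\bigl\langle x,\ y_n\ (n\in\zz)\ \big|\ y_n=y_{n+1}\,x\,y_{n+1}^{-1}\bigr\rangle ,
\end{equation}
the ascending union of the free groups $\langle x,y_n\rangle$ of rank two. The element $x$ normally generates $\Pi$. It also generates $H_1(T)\cong\zz$, and $H_k(T)=0$ for $k\ge2$. Hence
\begin{equation}\label{eq: contractible}
T\cup_xD^2\quad\text{is contractible.}
\end{equation}

Let $H$ be a group with a chosen element of infinite order, which we also call $x$. Put $\Pi_H=\Pi*_{\langle x\rangle}H$. This is the ascending union of its subgroups $H*\langle y_n\rangle$. For $H=\langle x\rangle$ it is $\Pi$.

\begin{lemma}\label{lem: Kurosh}
Let $S$ be a subgroup of a finitely generated subgroup of $\Pi_H$. If $S$ contains $H$ and is the normal closure of $H$ in $S$, then $S=H$. In particular $\Pi_H$ is not finitely generated.
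\end{lemma}

\begin{proof}
We have $H\subseteq S\subseteq H*\langle y_n\rangle$ for some $n$. By the Kurosh subgroup theorem $S=H*S'$. The factor $S'$ is the quotient of $S$ by the normal closure of $H$, so it is trivial. The last statement follows because $H$ normally generates $\Pi_H$ and $y_0\notin H$.
\end{proof}

\begin{lemma}\label{lem: criterion}
Let $G$ act freely, simplicially and cocompactly on a contractible simplicial complex $E$. Suppose that $E$ is the union of subcomplexes $Y$ and $K$, where $K$ is finite and $Y$, $K$ and $Y\cap K$ are connected. Suppose there is an epimorphism $\theta\colon\pi_1(Y)\to\Pi_H$ which maps the image of $\pi_1(Y\cap K)$ onto $H$. Then $G$ has no weak $\calz$-structure and is not QSF.
\end{lemma}

\begin{proof}
Suppose that $(\overline E,Z)$ is a weak $\calz$-structure, and put $E'=\overline E-Z$. The group $G$ is torsion-free, so it acts freely on $E'$. Thus $G\backslash E'$ is a compact aspherical ANR, homotopy equivalent to $G\backslash E$. Lifting gives proper maps $\alpha\colon E\to E'$ and $\beta\colon E'\to E$ and a proper homotopy from $\id_E$ to $\beta\circ\alpha$. Choose a subcomplex $U\subseteq E$, containing all but finitely many simplices, whose track under this homotopy lies in $E-K\subseteq Y$.

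The set $\alpha(U)\cup Z$ is compact and disjoint from the compact set $\beta^{-1}(K)$. So for small $\epsilon>0$ its track under $h_t$, $0\le t\le\epsilon$, misses $\beta^{-1}(K)$. Hence the inclusion $U\to Y$ is homotopic to $\beta\circ h_\epsilon\circ\alpha|_U$. The image of this map lies in a compact subset of $Y$. So for each component of $U$, the image of its fundamental group lies in a finitely generated subgroup of $\pi_1(Y)$.

The connected complex $Y$ is obtained from $U$ by adding finitely many simplices. Therefore $U$ has finitely many components, and $\pi_1(Y)$ is generated by the images of their fundamental groups and finitely many further elements. So $\pi_1(Y)$ is finitely generated. This contradicts Lemma \ref{lem: Kurosh}.

Next suppose that $E$ is QSF. Take the base point in $Y\cap K$. Let $C$ be a finite connected subcomplex which contains a neighborhood of $K$ and a loop in $Y$ that $\theta$ maps to $y_0$. Choose $q\colon D\to E$ as in the definition. Then $D$ is the union of $D_0=q^{-1}(Y)$ and a copy of $K$, and these meet in a copy of $Y\cap K$. Since $q$ is a homeomorphism over a neighborhood of $K$, the space $D_0$ is path connected and van Kampen's theorem applies. As $D$ is simply connected, the image of $\pi_1(Y\cap K)$ normally generates $\pi_1(D_0)$.

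Let $S\subseteq\Pi_H$ be the image of $\pi_1(D_0)$ under $\theta\circ q_*$. It contains $H$ and is the normal closure of $H$ in $S$. It lies in a finitely generated subgroup, because $D_0$ is compact. By Lemma \ref{lem: Kurosh}, $S=H$. But $y_0\in S$ by the choice of $C$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the: boundary} for $2$-complexes]
Apply Theorem \ref{the: realization} to $\pi=\{1\}$ and the above $T$. We get a torsion-free group $G$ and a finite free $G$-$CW$-complex $X$ of dimension at most two. By Lemma \ref{lem: flag} we may take $X$ to be simplicial. Let $E$ be obtained from $X$ by attaching $G\times D^2$ along the translates of an edge loop homotopic to $j(x)$. Up to $G$-homotopy equivalence, $E$ is the pushout of
\[
G\times(T\cup_xD^2)\longleftarrow G\times T\longrightarrow X .
\]
By \eqref{eq: contractible} and Theorem \ref{the: realization} (a), $E$ is contractible. So $G\backslash E$ is a finite aspherical $2$-complex.

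Let $K$ be a smaller concentric disk in the cell $\{1\}\times D^2$, and put $Y=E-\inte K$. Triangulate $E$ equivariantly so that $K$ is a subcomplex. The space $Y$ deformation retracts onto the union of $X$ and the cells $\{g\}\times D^2$ with $g\ne1$. By Theorem \ref{the: realization} (c), the map $\rho\colon X\to T$ extends over these cells, and so over $Y$. The extension has the right homotopy inverse $j$, and it sends $\partial K$ to a loop freely homotopic to $x$. After composition with an inner automorphism it induces an epimorphism
\begin{equation}\label{eq: theta}
\theta\colon\pi_1(Y)\to\Pi\quad\text{with}\quad\theta([\partial K])=x .
\end{equation}
Now apply Lemma \ref{lem: criterion} with $H=\langle x\rangle$.
\end{proof}

\section{Constructing closed aspherical manifolds}\label{sec: manifolds}

It remains to prove Theorem \ref{the: boundary} for manifolds. We use the reflection group trick of Davis \cite{Davis}, \cite[Chapter 11]{DavisBook}, in the following form. Let $V$ be a compact smooth aspherical $n$-manifold with non-empty boundary. Then there is a closed smooth aspherical $n$-manifold $M$ whose universal covering is a union of \emph{chambers} $w\widetilde V$. These are copies of $\widetilde V$ with disjoint interiors, indexed by the elements of a right-angled Coxeter group. For $w\ne1$ the chamber $w\widetilde V$ meets the union of the chambers of smaller word length in an $(n-1)$-disk in its boundary. Two chambers of equal length meet only inside that union.

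Since $\widetilde V$ is contractible, each chamber with $w\neq1$ deformation retracts onto its disk. Hence for a compact codimension zero submanifold $K$ of the interior of $\widetilde V$, the inclusion
\begin{equation}\label{eq: Davis}
\widetilde V-\inte K\longrightarrow\widetilde M-\inte K
\end{equation}
is a homotopy equivalence.

So we need a thickening of $G\backslash E$ in which the effect of removing the special $2$-cell can be had by removing a compact subset of the interior. We replace that cell by a contractible manifold whose boundary is not simply connected.

\begin{proof}[Proof of Theorem \ref{the: boundary} for manifolds]
Fix $n\ge4$ and keep $G$, $X$, $E$ and $Y$ from Section \ref{sec: boundary}. There is a compact contractible smooth $n$-manifold whose boundary is not simply connected, by \cite{Mazur} for $n=4$ and by \cite{Newman}, \cite{Kervaire} for $n\ge5$. Let $W$ be the boundary connected sum of two copies. The group $H=\pi_1(\partial W)$ is a non-trivial free product, so it has an element $x$ of infinite order. Represent $x$ by an embedded circle in $\partial W$.

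Let $V_0$ be a compact orientable smooth $n$-manifold with handles of index at most two which is homotopy equivalent to $G\backslash X$. The dual handles have index at least $n-2\ge2$, so $\partial V_0$ is connected and $\pi_1(\partial V_0)\to\pi_1(V_0)$ is onto. Hence the attaching loop of the last $2$-cell of $G\backslash E$ is represented by an embedded circle in $\partial V_0$.

Both circles have trivial normal bundles, since $\partial V_0$ and $\partial W$ are orientable. Glue $V_0$ to $W$ along tubular neighborhoods $S^1\times D^{n-2}$ of the circles, smooth the corners, and call the result $V$. As $W$ is contractible, $V\simeq G\backslash E$. So $V$ is aspherical, and $\widetilde V$ consists of a $G$-covering of $V_0$ homotopy equivalent to $X$ and of copies $gW$ of $W$ for $g\in G$.

Let $K\subseteq\widetilde V$ be the complement of an open collar in the copy $1\cdot W$. It lies in the interior of $\widetilde V$, and
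\[
\widetilde V-\inte K\simeq Y\cup_{S^1}\partial W .
\]
Here the circle maps to the boundary of the deleted disk in $Y$ and to $x$ in $\partial W$. By van Kampen's theorem, the map \eqref{eq: theta} and the identity of $H$ define an epimorphism
\[
\pi_1(\widetilde V-\inte K)\longrightarrow\Pi*_{\langle x\rangle}H=\Pi_H ,
\]
which maps $\pi_1(\partial K)$ onto $H$.

Let $M$ be obtained from $V$ by the reflection group trick, and triangulate it so that $K$ is a subcomplex of $\widetilde M$. By \eqref{eq: Davis}, the decomposition $\widetilde M=(\widetilde M-\inte K)\cup K$ satisfies the hypotheses of Lemma \ref{lem: criterion}. Hence $\pi_1(M)$ has no weak $\calz$-structure and is not QSF.
\end{proof}

\end{document}
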